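\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\oo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Nm}{\mathrm{N}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{Subconvexity for $\U(n+1)\times\U(n)$ with a saving of order $n^{-2}$}
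\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marshall proved the bound $L(1/2,\Pi\times\Sigma^\vee)\ll C(\Pi\times\Sigma^\vee)^{1/4-\delta}$ in the depth aspect for definite unitary groups $\U(n+1)\times\U(n)$, for all $\delta<1/(4n(n+1)(2n^2+3n+3))$. We prove it, for the same family, for all
\[
\delta<\frac1{4(n+1)(2n+1)}.
\]
We obtain the same exponent in the horizontal aspect of Hu and Nelson at depth $\p^2$, where the known saving was of order $n^{-5}$. If the form on $\U(n+1)$ is fixed up to twist, we obtain the Burgess-type exponent $1/(4(n+1)^2)$. The proof uses an averaged volume bound which saves in all $n$ directions of a centralizer, and an amplifier centred by means of the Hecke eigenvalues of the form on $\U(n)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $E/F$ be a CM extension. Let $V$ be a totally positive definite Hermitian space of dimension $n+1\ge2$ over $E$, and let $W\subset V$ be a hyperplane. Put $G=\U(V)$ and $H=\U(W)$. Fix a finite set $S$ of places of $F$ containing the infinite places and all places where these data ramify. Let $w\notin S$ be a place split in $E$. We write $\oo,\p,\varpi,q$ for the integers, the maximal ideal, a uniformizer and the residue cardinality of $F_w$.

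We consider automorphic representations $\pi$ of $G$ and $\sigma$ of $H$ satisfying the following conditions, which are (C1) and (C3)--(C5) of \cite{Mar}.
\begin{itemize}
\item[(F1)] $\pi$ and $\sigma$ are unramified outside $S\cup\{w\}$. At the finite places of $S$ they have nonzero vectors invariant under fixed compact open subgroups. Their archimedean components lie in fixed finite sets.
\item[(F2)] $\pi$ and $\sigma$ are tempered, and $\mathrm{Hom}_{H_v}(\pi_v,\sigma_v)\ne0$ for all $v$. They have weak base changes $\Pi$ and $\Sigma$ which are Hermitian Arthur parameters in the sense of \cite[\S1.1.3]{BPCZ}.
\end{itemize}
Marshall's family $\mathcal F_{\rm SC}$ consists of the pairs satisfying (F1), (F2) and the following condition at a fixed place $w$. The representations $\pi_w$ and $\sigma_w$ are principal series, their $2n+1$ inducing characters are trivial on $1+\p^{2l}$ for some $l\ge1$, and all ratios of two of these characters have conductor $\p^{2l}$.

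\subsection{Previous results}
We express all bounds in the form $C^{1/4-\delta}$, where $C$ is the analytic conductor.

Marshall \cite[Theorem 1.6]{Mar} proved that on $\mathcal F_{\rm SC}$ one may take any
\[
\delta<\frac1{4n(n+1)(2n^2+3n+3)}.
\]
To my knowledge this is the best exponent known for this family in general rank. Nelson \cite{Nel} treated the archimedean aspect, with $\delta\asymp n^{-5}$. Hu and Nelson \cite[Theorem 1.2]{HN} allowed $w$ to vary and treated all stable pairs of even depth. For $n\ge2$ and tempered $\sigma$, their range is
\[
\delta<\frac1{4n(n+1)\big((2(n+1)^2-n)(n+1)+1\big)}.
\]
In the different setting of the $t$-aspect on $\GL_{n+1}\times\GL_n$ over $\mathbb Q$, Yang \cite[Theorem A]{Yang} obtained $\delta\asymp n^{-4}$ in general. He obtained $\delta<1/(4n(n+1)(3n-1))$ when the fixed form on $\GL_{n+1}$ is tempered.

\subsection{New results}

\begin{theorem}\label{thmA}
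For $(\pi,\sigma)\in\mathcal F_{\rm SC}$ we have
\[
L(1/2,\Pi\times\Sigma^\vee)\ll C(\Pi\times\Sigma^\vee)^{1/4-\delta}
\qquad\text{for every }\ \delta<\frac1{4(n+1)(2n+1)}.
\]
\end{theorem}

This is a special case of a more general result. Let $c\ge2$ be an integer, and put
\[
l=\lceil c/2\rceil,\qquad Q=q^l.
\]
Fix an additive character $\psi$ of $F_w$ of conductor $\oo$. Let $K(l)$ be the principal congruence subgroup of level $\p^l$ in $\GL_m(\oo)$. Each $\tau\in M_m(\oo)$ defines a character
\[
\chi_\tau(1+x)=\psi\big(\varpi^{-c}\tr(\tau x)\big)
\]
of $K(l)$. A monic polynomial of degree $m$ over $\oo$, with companion matrix $\tau$, is a \emph{parameter of depth $c$} of a representation of $\GL_m(F_w)$ if the representation contains $\chi_\tau$. Following \cite{HN}, where $c$ is even, we impose this stability condition:
\begin{itemize}
\item[(F3)] $\pi_w$ and $\sigma_w$ have parameters $D$ and $P$ of depth $c$ which are coprime modulo $\p$.
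\end{itemize}
We work in either of two regimes.
\begin{itemize}
\item[(D)] \emph{Depth aspect.} The place $w$ is fixed, $c$ is arbitrary, and $P$ is squarefree modulo $\p$.
\item[(H)] \emph{Horizontal aspect.} We have $c=2$, and $w$ is arbitrary.
\end{itemize}

\begin{example}\label{ex}
Consider an irreducible principal series induced from characters $\chi_i$ which are trivial on $1+\p^c$. Write $\chi_i(1+x)=\psi(\varpi^{-c}t_ix)$ for $x\in\p^l$, with $t_i\in\oo$. Then $\prod_i(X-t_i)$ is a parameter of depth $c$.

Indeed, let $\tau$ have diagonal entries $t_i$, superdiagonal entries $1$, and all other entries $0$. It is conjugate under $\GL_m(\oo)$ to the companion matrix. If $B$ is the upper triangular Borel subgroup, then $\chi_\tau$ agrees with the inducing character on $B\cap K(l)$. So there is a $\chi_\tau$-eigenvector supported on $BK(l)$.

A ratio $\chi_i/\chi_j$ has conductor $\p^c$ exactly when $t_i\not\equiv t_j\pmod\p$. Hence $\mathcal F_{\rm SC}$ satisfies (F3) and (D), with $c=2l$.
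\end{example}

With $S'=S\cup\{w\}$, define the ratio of partial $L$-values
\[
\cL(\pi,\sigma)=\frac{L^{S'}(1/2,\Pi\times\Sigma^\vee)}{L^{S'}(1,\pi,\mathrm{Ad})\,L^{S'}(1,\sigma^\vee,\mathrm{Ad})}.
\]
Up to bounded factors, this is the quantity estimated in \cite{HN}. Its convexity bound is $Q^{n(n+1)+\eps}$, corresponding to $C=Q^{4n(n+1)}$.

\begin{theorem}\label{thmB}
Assume {\rm(F1)--(F3)}, and either {\rm(D)} or {\rm(H)}.
\begin{enumerate}
\item[(a)] We have
\[
\cL(\pi,\sigma)\ll_\eps Q^{\,n(n+1)-\frac n{2n+1}+\eps}.
\]
\item[(b)] If $\pi$ ranges over the twists of one fixed representation by automorphic characters, then
\[
\cL(\pi,\sigma)\ll_\eps Q^{\,n(n+1)-\frac n{n+1}+\eps}.
\]
\end{enumerate}
In regime {\rm(H)} the implied constants do not depend on $w$.
\end{theorem}

Part (b) corresponds to $\delta<1/(4(n+1)^2)$. The limiting values of $1/\delta$ compare as follows.
\[
\begin{array}{l|ccc|c}
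 & n=2&n=3&n=4& n\to\infty\\ \hline
\text{Hu--Nelson}&1176&5616&18480&\sim8n^5\\
\text{Marshall}&408&1440&3760&\sim8n^4\\
\text{Theorems \ref{thmA} and \ref{thmB}(a)}&60&112&180&\sim8n^2\\
\text{Theorem \ref{thmB}(b)}&36&64&100&\sim4n^2
\end{array}
\]
For $n=1$ we recover the known exponent $1/24$ of Iwaniec--Sarnak \cite{IS} (see also \cite{HS} for the depth aspect) and the Burgess exponent $1/16$. The exponents are new for $n\ge2$. Improving the exponent in higher rank was raised as a problem in \cite[Remark 1.4]{Nel}.

Regime (D) is wider than $\mathcal F_{\rm SC}$: it allows odd $c$, representations outside the principal series, and repeated roots of $D$. We do not cover the whole range of \cite{HN}. In particular we do not treat varying $w$ with $c>2$, or repeated roots of $P$ in the depth aspect.

\subsection{Method}
We use the framework of \cite{Mar,Nel,HN}: microlocal test vectors as in \cite{NV}, an amplified relative trace inequality, and Marshall's idea of averaging over the centralizer of the parameter of $\sigma_w$. There are two new ingredients.

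The first is Proposition \ref{count}. The volume bound of \cite{Mar} saves at most $Q^{1/2}$ in each term of the geometric side. We index the terms by vectors on a Hermitian sphere, and turn the volume problem into a problem about factoring a polynomial. This saves $Q^n$ on average.

The second concerns the amplifier. With the usual Hecke operators, vectors with small denominators occur with very large multiplicity, and this would cancel much of the gain. We subtract from the first Hecke operator of $G$ a constant determined by $\sigma$. An exact identity, \eqref{centre}, then removes these multiplicities. We amplify with the resulting eigenvalue $\beta_v$ and with $|\beta_v|^2-1$, a variant of the amplifier of \cite{IS}. Thus only operators of bounded degree occur.

\section{Test vectors and the period bound}

\subsection{Notation}
After rescaling the form we have an orthogonal decomposition $V=W\oplus Ee$ with $\langle e,e\rangle=1$. The group $H$ is the stabilizer of $e$. Fix a lattice $L=L_W\oplus\cO_Ee$ which is integral, and self-dual outside $S$. We may assume that $S$ contains a finite place.

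For $v\notin S$ let $K_v$ be the stabilizer of $L_v$, and put $K_{H,v}=K_v\cap H_v$. ``Unramified'' and ``spherical'' refer to these groups, and we give them volume $1$. Fix any Haar measures at $S$. The quotients $[G]=G(F)\backslash G(\A)$ and $[H]=H(F)\backslash H(\A)$ are compact. We write $f^\vee(g)=\overline{f(g^{-1})}$. Implied constants may depend on $\eps$ and on the fixed data. They may depend on $w$ only in regime (D).

At a split place $v\notin S$, with residue cardinality $q_v$, we have $L_v=\Lambda_0\oplus\Lambda_0^*$. Here $\Lambda_0$ is a free $\cO_v$-module of rank $n+1$, and $\Lambda_0^*$ is its dual. The group $G_v=\GL(\Lambda_0\otimes F_v)$ acts on the second summand of $V_v$ by the contragredient. We write $z=(z_+,z_-)$ for $z\in V_v$. If $z\in G_ve$, then $z_-(z_+)=1$.

\subsection{A polynomial model at $w$}
Let $D,P\in\oo[X]$ be monic of degrees $n+1$ and $n$, and coprime modulo $\p$. Put
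\[
\cM=\{A\in\oo[X]:\deg A\le n\},\qquad R=\{a\in\oo[X]:\deg a<n\}.
\]
We identify $\cM$ with the ring $\oo[X]/(D)$, in which $P$ is a unit. We identify $R$ with the ring $\oo[X]/(P)$, and write $[f]$ for the remainder of a polynomial $f$ modulo $P$.

We have $\cM=R\oplus\oo P$. Identify $\Lambda_0$ at $w$ with $\cM$ in such a way that $e_+=P$ and $e_-$ is the coefficient of $X^n$. Then $K_{H,w}=\GL_\oo(R)$. Let $\tau\in\mathrm{End}_\oo(\cM)$ be multiplication by $X$ modulo $D$. Its $R\times R$ block $\tau_H$ is multiplication by $X$ modulo $P$. So $\tau$ and $\tau_H$ are integrally conjugate to the companion matrices of $D$ and $P$, and $\chi_\tau$ restricts to $\chi_{\tau_H}$ on $K_H(l)=K(l)\cap H_w$. Since $P$ is a unit modulo $D$,
\begin{equation}\label{cyclic}
e_+,\tau e_+,\dots,\tau^ne_+\ \text{ is an $\oo$-basis of }\cM.
\end{equation}
We regard $R^\times=\oo[\tau_H]^\times$ as a subgroup of $K_{H,w}$.

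The symmetric pairing $(A,A')\mapsto e_-(AA'P^{-1}\bmod D)$ on $\cM$ is perfect. We use it to identify $\Lambda_0^*$ with $\cM$, so that
\[
L_w=\cM^2,\qquad e=(P,P).
\]
The operator $\tau$ is self-adjoint and $R=P^\perp$, so $\tau_H$ is self-adjoint too. Therefore $f(\tau)\in\oo[\tau]^\times$ and $s\in R^\times$ act on $\cM^2$ by
\begin{align}
f(\tau)\cdot(A,A^*)&=(fA,\ f^{-1}A^*)\bmod D,\label{actG}\\
s\cdot(bP+a,\ b^*P+a^*)&=(bP+[sa],\ b^*P+[s^{-1}a^*]),\label{actH}
\end{align}
where $b,b^*\in\oo$ and $a,a^*\in R$.

\subsection{Test vectors}
For $\xi\in\pi_v$ and $\xi'\in\sigma_v$ put
\[
\cP_v(\xi,\xi')=\int_{H_v}\langle\pi_v(h)\xi,\xi\rangle\,\overline{\langle\sigma_v(h)\xi',\xi'\rangle}\,dh.
\]
This is a real number. For even $c$ the next lemma is essentially contained in \cite{Mar,HN}.

\begin{lemma}\label{test}
Assume {\rm(F3)}. There are a unit eigenvector $\xi\in\pi_w$ of $\oo[\tau]^\times K(l)$ and a unit eigenvector $\xi'\in\sigma_w$ of $R^\times$ such that $\cP_w(\xi,\xi')\ge Q^{-n^2}$.
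\end{lemma}

\begin{proof}
Let $\mathcal E\subset\pi_w$ and $\mathcal E'\subset\sigma_w$ be the eigenspaces of $\chi_\tau$ and $\chi_{\tau_H}$. They are nonzero and finite dimensional. They are stable under the compact abelian groups $\oo[\tau]^\times$ and $R^\times$ respectively. Choose orthonormal bases of eigenvectors for these groups. Put $l'=c-l\ge1$ and $\mathfrak M=\mathrm{End}_\oo(\cM)$.

Suppose that $\xi\in\mathcal E$, $h\in H_w$ and $\langle\pi_w(h)\xi,\xi\rangle\ne0$. Then $\chi_\tau$ agrees with its $h$-conjugate on $1+\p^l(\mathfrak M\cap h\mathfrak Mh^{-1})$. Taking dual lattices for the trace form gives
\[
\tau-h\tau h^{-1}\in\p^{l'}(\mathfrak M+h\mathfrak Mh^{-1}).
\]
So $\tau_1=h\tau_2h^{-1}$ for some $\tau_1,\tau_2\equiv\tau\pmod{\p^{l'}}$. Then $h\tau_2^ie_+=\tau_1^ie_+$ for all $i$, and \eqref{cyclic} gives $h\in K_H(l')$.

The groups $K(l')$ and $K_H(l')$ preserve $\mathcal E$ and $\mathcal E'$ respectively. Summing over our two bases, we get
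\begin{equation}\label{traces}
\sum_{\xi,\xi'}\cP_w(\xi,\xi')=\int_{K_H(l')}\tr(h|\mathcal E)\,\overline{\tr(h|\mathcal E')}\,dh.
\end{equation}
We claim that only $K_H(l)$ contributes. If $c$ is even then $l'=l$. If $c=2l'+1$, let $h=1+\varpi^{l'}x\in K_H(l')\smallsetminus K_H(l)$. Then $xe_+=0$ and $x\not\equiv0\pmod\p$, so $\tau x-x\tau\not\equiv0\pmod\p$ by \eqref{cyclic}. For $k=1+\varpi^{l'}y\in K(l')$ we have
\[
\chi_\tau(hkh^{-1}k^{-1})=\psi\big(\varpi^{-1}\tr((\tau x-x\tau)y)\big),
\]
which differs from $1$ for some $y$. Thus $h|\mathcal E$ is conjugate to a multiple of itself by a scalar other than $1$, and it has trace $0$. This proves the claim.

So \eqref{traces} equals $\dim\mathcal E\cdot\dim\mathcal E'\cdot\vol K_H(l)$. Some term is therefore at least $\vol K_H(l)\ge Q^{-n^2}$.
\end{proof}

\subsection{The period bound}
Let $\cV_N$ be the set of split places $v\notin S'$ with $N<q_v\le2N$. For large $N$ we have $|\cV_N|\asymp N/\log N$. At a split place $v\notin S'$, let $\lambda_\pi(v)$ and $\lambda_\sigma(v)$ be the traces of the unitarily normalized Satake parameters.

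\begin{theorem}\label{period}
Assume {\rm(D)} or {\rm(H)}, and let $Q$ be sufficiently large. Let $\pi,\sigma$ be automorphic representations of $G,H$, with $\pi_\infty$ in a fixed finite set. Suppose that $\lambda_\sigma(v)\ll q_v^{1/2}$ at all split $v\notin S'$.

Let $\phi\in\pi$ and $\Psi\in\sigma$ be unit vectors which are spherical outside $S'$. Suppose that $\phi$ is invariant under fixed compact open subgroups $K_v$ at the finite places of $S$, that $\phi$ is an eigenvector of $\oo[\tau]^\times K(l)$, and that $\Psi$ is an eigenvector of $R^\times$. Put $\cP=\int_{[H]}\phi\overline\Psi$. Then
\[
|\cP|^2\ll Q^{\,n-\frac n{2n+1}+\eps}.
\]
If moreover $\sigma$ is tempered and
\begin{equation}\label{RS}
\sum_{v\in\cV_N}|\lambda_\pi(v)|\gg N/\log N\qquad\text{for }N=Q^{n/(n+1)},
\end{equation}
then $|\cP|^2\ll Q^{\,n-\frac n{n+1}+\eps}$.
\end{theorem}

We prove this in \S\S\ref{sec:count}--\ref{sec:amp}. First we deduce the main theorems.

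\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Only finitely many pairs have bounded $Q$, so we may take $Q$ large. We quote two results, as does \cite[\S7]{Mar}.

The first is the Ichino--Ikeda formula \cite[Theorem 1.1.6.1]{BPCZ}. Under (F2), for factorizable unit vectors which are spherical outside $S'$, it gives
\[
|\cP|^2\asymp\cL(\pi,\sigma)\prod_{v\in S'}\cP_v(\phi_v,\Psi_v).
\]
The second is \cite[Lemma 5.2]{Nel}, restated in \cite[Lemma 7.1]{Mar}. Under (F1) and (F2), at each finite $v\in S$ there are unit vectors $\phi_v,\Psi_v$, invariant under fixed compact open subgroups, with $|\cP_v(\phi_v,\Psi_v)|\gg1$. The same lower bound can be arranged at infinity, where the groups are compact and only finitely many distinguished pairs occur.

At $w$ we use the vectors of Lemma \ref{test}. This gives $\cL(\pi,\sigma)\ll Q^{n^2}|\cP|^2$, and Theorem \ref{thmB}(a) follows from Theorem \ref{period}.

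For (b) we must check \eqref{RS}. Twisting does not change $|\lambda_\pi(v)|$, so we may take $\pi$ fixed. Its base change $\Pi$ is an isobaric sum of distinct conjugate self-dual cuspidal representations. By \cite{JS,Sha}, the partial $L$-function of $\Pi\times\Pi^\vee$ has a pole at $s=1$, and no other zero or pole on $\mathrm{Re}\,s=1$. Apply the Wiener--Ikehara theorem to its logarithmic derivative. By temperedness, higher prime powers and primes of $E$ not split over $F$ are negligible. We obtain $\sum_{v\in\cV_N}|\lambda_\pi(v)|^2\gg N/\log N$ for large $N$. Since $|\lambda_\pi(v)|\le n+1$, this implies \eqref{RS}.

Finally, Theorem \ref{thmB}(a) applies to $\mathcal F_{\rm SC}$ by Example \ref{ex}. On that family the omitted finite Euler factors are $\asymp1$, the adjoint $L$-values are $\ll Q^\eps$, and $C(\Pi\times\Sigma^\vee)\gg Q^{4n(n+1)}$; see \cite[\S7.2 and Remark 3]{Mar}. Theorem \ref{thmA} follows, because
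\[
n(n+1)-\frac n{2n+1}=4n(n+1)\Big(\frac14-\frac1{4(n+1)(2n+1)}\Big).\qedhere
\]
\end{proof}

\section{The averaged volume bound}\label{sec:count}

In regime (D) put $r=\ord_\p(2)+1$. Since $Q$ is large, we may assume that $l\ge2r$. In regime (H) put $r=0$. Define
\[
\cX=\big\{(A,A^*)\in\cM^2:\ A\equiv A^*\equiv P\bmod\p^r,\quad AA^*\equiv P^2\bmod(D,\p^l)\big\}.
\]
For $z\in V_w$ put
\[
\nu(z)=\vol\{s\in R^\times:sz\in\cX\},
\]
where $R^\times$ has total volume $1$. The function $\nu$ is supported on $L_w=\cM^2$.

\begin{prop}\label{count}
Let $\fa\subset\cO_E$ be an ideal prime to $S'$ whose norm $M$ satisfies
\begin{equation}\label{range}
4^{[F:\mathbb Q]}M<Q^2.
\end{equation}
For $x\in H(\A)$, let $Z(x,\fa)$ be the set of $z\in V$ such that $\langle z,z\rangle=1$, $\langle z,e\rangle\ne0$, and $x_v^{-1}z\in\fa^{-1}L_v$ for all finite $v$. Then, uniformly in $x$,
\[
\sum_{z\in Z(x,\fa)}\nu(x_w^{-1}z)\ll Q^\eps\Big(1+\frac MQ\Big)^n.
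\]
\end{prop}

\subsection{Two arithmetic facts}
Let $L_x\subset W$ be the integral lattice with completions $x_vL_{W,v}$. Write $z\in Z(x,\fa)$ as $z=y+te$, with $y\in\fa^{-1}L_x$ and $0\ne t\in\fa^{-1}$. Then $\langle y,y\rangle+t\bar t=1$. In particular, $y$ and $t$ have size at most $1$ at every infinite place.

\begin{lemma}\label{arith}
\begin{enumerate}
\item[(i)] Each $y$ arises from $O(M^\eps)$ elements of $Z(x,\fa)$.
\item[(ii)] If $q^{2m}>4^{[F:\mathbb Q]}M$, then $y$ is determined by the class of $x_w^{-1}y$ in $L_{W,w}/\p^mL_{W,w}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The vector $y$ determines $t\bar t$. It therefore determines the norm of the nonzero integral ideal $t\fa$, and this norm is at most $M$. There are $O(M^\eps)$ ideals of that norm. The ideal $t\fa$ and the number $t\bar t$ determine $t$ up to a unit of absolute value $1$ at all infinite places, that is, up to a root of unity.

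(ii) Suppose that $y\ne y'$ have the same class. Then $\langle y-y',y-y'\rangle$ lies in $\p^{2m}(\Nm_{E/F}\fa)^{-1}$, and all its real conjugates lie in $(0,4]$. Taking norms gives $q^{2m}/M\le4^{[F:\mathbb Q]}$.
\end{proof}

If $x_w^{-1}z=(bP+a,b^*P+a^*)$, then $x_w^{-1}y=(a,a^*)$, and $(b,b^*)$ is the image of $t$ in $E_w=F_w\times F_w$.

\subsection{The depth aspect}
Here $P$ is squarefree modulo $\p$. So $R$ is a product of at most $n$ rings of integers of unramified extensions of $F_w$. We give $\cM$ and $R$ the maximum norm on coefficients, and we give $R$ additive Haar measure of total mass $1$.

For $\alpha\in\p^rR$ put $A_\alpha=P+\alpha$. Let $A_\alpha^\dagger\in\cM$ be the element $P^2/A_\alpha$ of $\oo[X]/(D)$. If $(A_\alpha,A^*)\in\cX$, then $A^*\equiv A_\alpha^\dagger\pmod{\p^l}$. For $j\ge0$ put
\[
\kappa_j(\alpha)=\#\,\oo[X]/(A_\alpha,A_\alpha^\dagger,\p^j).
\]
This depends only on $\alpha$ modulo $\p^j$. The next two lemmas show that $\kappa_j$ controls the failure of transversality between $\cX$ and the $R^\times$-orbits, and that it is small on average.

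\begin{lemma}\label{linear}
Let $l/2\le m\le l$ and $j=l-m$. Let $z=(A_\alpha,A^*)\in\cX$. The proportion of $s\in1+\p^mR$ with $sz\in\cX$ is at most $q^{-nj}\kappa_j(\alpha)$.
\end{lemma}

\begin{proof}
Write $A=A_\alpha$ and $s=1+\varpi^m\eta$ with $\eta\in R$. Since $2m\ge l$, formula \eqref{actH} gives
\[
sz\equiv(A+\varpi^m[\eta A],\ A^*-\varpi^m[\eta A^*])\pmod{\p^l}.
\]
So $sz\in\cX$ implies
\begin{equation}\label{lin}
[\eta A]A^*-A[\eta A^*]\equiv0\bmod(D,\p^j).
\end{equation}
Divide by $P$ in $\oo[X]$, writing $\eta A=gP+[\eta A]$ and $\eta A^*=g^*P+[\eta A^*]$. The left side of \eqref{lin} equals $P(Ag^*-gA^*)$. It has degree at most $2n-1$, so $Ag^*-gA^*$ has degree at most $n-1$. Now $P$ is a unit modulo $D$, and $D$ is monic of degree $n+1$. Hence \eqref{lin} gives
\[
Ag^*-gA^*\equiv0\pmod{\p^j}.
\]
Thus $g$ lies in the kernel of multiplication by $A^*$ on the finite ring $\oo[X]/(A,\p^j)$. This kernel has the same size as the cokernel, namely $\kappa_j(\alpha)$.

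The polynomial $A$ is monic of degree $n$, and $\deg g<n$. So there are at most $\kappa_j(\alpha)$ possibilities for $g$ modulo $\p^j$. Finally, the map $\eta\mapsto g$ is an $\oo$-linear endomorphism of $R$. It is the identity modulo $\p$, because $A\equiv P\pmod\p$, so it is an automorphism. Hence at most $\kappa_j(\alpha)$ of the $q^{nj}$ classes $\eta\bmod\p^j$ can occur.
\end{proof}

\begin{lemma}\label{mean}
We have $\int_{\p^rR}\kappa_j(\alpha)\,d\alpha\le|2|^{-n}(j+1)^n$.
\end{lemma}

\begin{proof}
Let $\theta\in R$ be the class of $X$. Then $P'(\theta)$ is a unit. By Hensel's lemma, $A_\alpha$ has a unique root $\theta_\alpha\in\theta+\p R$. Subtracting the equations for $\theta_\alpha$ and $\theta_{\alpha'}$ gives
\[
|\theta_\alpha-\theta_{\alpha'}|\le|\alpha-\alpha'|,\qquad\text{and in particular}\qquad|\theta_\alpha-\theta|\le q^{-r}.
\]
The map $X\mapsto\theta_\alpha$ defines an isomorphism $\oo[X]/(A_\alpha)\to R$, since it does so modulo $\p$. Hence
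\[
\kappa_j(\alpha)=\#R/(\Phi(\alpha),\p^j),\qquad\text{where }\Phi(\alpha)=A_\alpha^\dagger(\theta_\alpha).
\]

Put $\Delta_\alpha=A_\alpha^\dagger-A_\alpha\in\cM$, so that $\Phi(\alpha)=\Delta_\alpha(\theta_\alpha)$. In $\oo[X]/(D)$ we have
\[
\Delta_\alpha=-2\alpha+\frac{\alpha^2}{P+\alpha}.
\]
So $|\Delta_\alpha|\le q^{-r}$, and $\Delta_\alpha-\Delta_{\alpha'}$ differs from $-2(\alpha-\alpha')$ by an element of norm at most $q^{-r}|\alpha-\alpha'|$. It follows that
\[
\Phi(\alpha)-\Phi(\alpha')=(\Delta_\alpha-\Delta_{\alpha'})(\theta_\alpha)+\big(\Delta_{\alpha'}(\theta_\alpha)-\Delta_{\alpha'}(\theta_{\alpha'})\big)
\]
also differs from $-2(\alpha-\alpha')$ by an element of norm at most $q^{-r}|\alpha-\alpha'|$. Since $q^{-r}<|2|$, we conclude that
\[
|\Phi(\alpha)-\Phi(\alpha')|=|2|\,|\alpha-\alpha'|.
\]
The push-forward of $d\alpha$ under $\Phi$ is therefore at most $|2|^{-n}$ times Haar measure.

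It remains to show that $\int_R\#R/(u,\p^j)\,du\le(j+1)^n$. This integral factors over the components of $R$. A component with residue cardinality $q'$ contributes at most $\sum_{i=0}^j(q')^i\vol\{u:\ord u\ge i\}=j+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count} in regime {\rm(D)}]
Let $m$ be the least integer with $m\ge l/2$ and $q^{2m}>4^{[F:\mathbb Q]}M$. Then $r\le m\le l$ and $q^{2m}\ll Q+M$. Put $j=l-m$, so that $j\le m$.

List the vectors $x_w^{-1}z$ with $z\in Z(x,\fa)$ and $\nu(x_w^{-1}z)\neq0$ as $z_i=(b_iP+a_i,\ b_i^*P+a_i^*)$. Then $b_i\in1+\p^r$. By Lemma \ref{arith}, each class of $(a_i,a_i^*)$ modulo $\p^m$ occurs for $O(M^\eps)$ indices $i$.

The map $(A,A^*)\mapsto(b_i^{-1}A,b_iA^*)$ preserves $\cX$ and commutes with $R^\times$, so it preserves $\nu$. Following it by the action of $b_i\in R^\times$ takes $z_i$ to $(P+a_i,\ b_ib_i^*P+a_i^*)$. We may therefore assume that $b_i=1$ for all $i$, without changing $\nu(z_i)$ or $(a_i,a_i^*)$.

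Fix a coset $\mathcal C$ of $1+\p^mR$ in $R^\times$. Let $\nu_{\mathcal C}(z_i)$ be the proportion of $s\in\mathcal C$ with $sz_i\in\cX$. If this is nonzero, choose such an element $s_i$, and write $s_iz_i=(A_{\alpha_i},A_i^*)$. Lemma \ref{linear} gives
\[
\nu_{\mathcal C}(z_i)\le q^{-nj}\kappa_j(\alpha_i).
\]
Since $A_i^*\equiv A_{\alpha_i}^\dagger\pmod{\p^l}$, the coset $\mathcal C$ and the class of $\alpha_i$ modulo $\p^m$ determine $z_i$ modulo $\p^m$. So each class of $\alpha_i$ modulo $\p^m$ occurs $O(M^\eps)$ times. By Lemma \ref{mean},
\[
\sum_i\nu_{\mathcal C}(z_i)\ll M^\eps q^{-nj}\sum_{\alpha\in\p^rR/\p^mR}\kappa_j(\alpha)\ll M^\eps(l+1)^nq^{n(m-j)}.
\]
Here $q^{m-j}=q^{2m}/Q\ll1+M/Q$. Averaging over $\mathcal C$ completes the proof.
\end{proof}

\subsection{The horizontal aspect}

\begin{proof}[Proof of Proposition \ref{count} in regime {\rm(H)}]
Now $l=1$ and $Q=q$. We work modulo $\p$, and put $\bar R=\F_q[X]/(P)$. Let $z=y+te\in Z(x,\fa)$, and let $(bP+a,b^*P+a^*)$ be the reduction of $x_w^{-1}z$. We have $(b,b^*)\ne(0,0)$. Otherwise $t\in\p\fa^{-1}$, which gives $1\ge\Nm_{E/\mathbb Q}(t)\ge q^2/M$ and contradicts \eqref{range}.

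Let $\mathfrak i$ be the ideal of $\bar R$ generated by $a$ and $a^*$, and put $k=\dim_{\F_q}\mathfrak i$. We first show that
\begin{equation}\label{finite}
\nu(x_w^{-1}z)\ll q^{-k}.
\end{equation}
Suppose that $s\in\bar R^\times$ moves our vector to a pair $(A,A^*)$ with $AA^*\equiv P^2\bmod D$. Then
\[
AA^*=P^2+DY\qquad\text{with }\deg Y<n.
\]
Reducing modulo $P$ gives $DY\equiv aa^*\pmod P$. So $Y$ does not depend on $s$. The polynomial $P^2+DY$ is nonzero, because $D$ and $P$ are coprime.

If $b\ne0$, then $A$ is a divisor of this fixed polynomial with leading coefficient $b$. So there are at most $2^{2n}$ possible pairs $(A,A^*)$. The same holds if $b^*\ne0$. If $s$ and $s'$ give the same pair, then $s'/s-1$ annihilates $\mathfrak i$. Since $\mathfrak i$ is principal, its annihilator has $q^{n-k}$ elements. As $|\bar R^\times|\ge(q-1)^n$, this proves \eqref{finite}.

The ring $\bar R$ has at most $2^n$ ideals. In view of \eqref{finite} and Lemma \ref{arith}(i), it now suffices to prove the following: for a given $\mathfrak i$ of dimension $k$, there are $O(M^k)$ vectors $y$ for which $x_w^{-1}y$ reduces into $\mathfrak i\oplus\mathfrak i$.

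The lattices $L_x$ lie in finitely many $H(F)$-orbits. So $L_x$ has a $\mathbb Z$-basis $(g_j)$ whose archimedean sizes are $O(1)$. Fix three distinct elements of $\cO_F$. They remain distinct modulo $\p$, since $q$ is large. Consider vectors $f_i=\sum_jc_{ij}g_j$ for $1\le i\le k$, where each $c_{ij}$ is one of these three elements.

The map $y\mapsto(\langle y,f_i\rangle)_i$ modulo $\p$ induces two linear maps $\mathfrak i\to\F_q^k$, one for each summand of $\mathfrak i\oplus\mathfrak i$. Each of the two determinants is a polynomial in the $c_{ij}$, of degree at most $1$ in each variable. Each is a nonzero polynomial, because $L_x$ is self-dual at $w$. Their product has degree at most $2$ in each variable, so it is nonzero for some permitted choice of the $c_{ij}$.

For this choice, the numbers $\langle y,f_i\rangle$ determine $x_w^{-1}y$ modulo $\p$. By Lemma \ref{arith}(ii) they determine $y$. Each of these $k$ numbers lies in $\fa^{-1}$ and is $O(1)$ at all infinite places. Each of the $M$ cosets of $\cO_E$ in $\fa^{-1}$ contains $O(1)$ such numbers. This gives the required count $O(M^k)$.
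\end{proof}

\section{The relative trace inequality}\label{sec:trace}

From now on we are in the setting of Theorem \ref{period}.

\subsection{The basic test function}
Put $J=\{g\in\oo[\tau]^\times:g\equiv1\bmod\p^r\}\cdot K(l)$. By \eqref{actG} and \eqref{cyclic},
\begin{equation}\label{J}
Je\subset\cX,\qquad J\cap H_w=K_H(l).
\end{equation}
Also $[J:K(l)]\asymp Q^{n+1}$, so
\begin{equation}\label{volJ}
\frac{\vol(J\cap H_w)}{\vol(J)}\asymp\frac{Q^{-n^2}}{Q^{n+1-(n+1)^2}}=Q^n.
\end{equation}
At the finite places $v\in S$, shrink $K_v$ so that it preserves $L_v$ and so that $\langle ge,e\rangle\ne0$ for all $g\in K_v$.

Define $f_0=\bigotimes_vf_{0,v}$ as follows. At infinity, take the character of $\pi_\infty$ multiplied by $\dim\pi_\infty/\vol(G_\infty)$. At finite $v\ne w$, take $\vol(K_v)^{-1}\one_{K_v}$. At $w$, take $\vol(J)^{-1}$ times the character by which $J$ acts on $\phi$, extended by zero. Then
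\[
f_0=f_0^\vee=f_0*f_0,\qquad\pi(\overline{f_0})\phi=\phi.
\]

Let $\cV$ be a set of at most two split places outside $S'$. Let $f$ be a locally constant, compactly supported function on $G_\cV=\prod_{v\in\cV}G_v$. We write $\tilde f$ for the function on $G(\A)$ obtained from $f_0$ by replacing its components at $\cV$ by $f$. For $\Psi'\in L^2([H])$ define
\[
\Theta_{\Psi'}[f](g)=\sum_{\gamma\in H(F)\backslash G(F)}\int_{H(\A)}\Psi'(x)\tilde f(x^{-1}\gamma g)\,dx\qquad(g\in[G]).
\]
We abbreviate $\Theta_\Psi$ to $\Theta$. Unfolding gives
\begin{align}
\langle\phi,\Theta[f]\rangle&=\int_{[H]}\big(\pi(\bar f)\phi\big)\overline\Psi,\label{spec}\\
\langle\Theta_{\Psi_1}[f_1],\Theta_{\Psi_2}[f_2]\rangle&=\iint_{[H]^2}\Psi_1(x)\overline{\Psi_2(y)}\sum_{\gamma\in G(F)}\tilde k(x^{-1}\gamma y)\,dx\,dy,\qquad k=f_1*f_2^\vee.\label{geom}
\end{align}
For any $k$, let $I(k)$ denote the right side of \eqref{geom} with $\Psi_1=\Psi_2=\Psi$.

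\subsection{Bounding the geometric side}
For a function $k$ on $G_\cV$, define a function $k^\sharp$ on $V_\cV$, supported on the orbit of $e$, by
\[
k^\sharp(ge)=\int_{H_\cV}|k(gh)|\,dh.
\]
We use the same notation at other places and adelically. We say that $k$ has \emph{size} $(\omega_0,\omega_1)$ if
\[
k^\sharp\le\sum_\fa c_\fa\one_{\fa^{-1}L_\cV},\qquad c_\fa\ge0,\qquad\sum_\fa c_\fa\ll\omega_0,\qquad\sum_\fa c_\fa(\Nm\fa)^n\ll\omega_1.
\]
Here $\fa$ runs over finitely many integral ideals supported above $\cV$. Sizes multiply componentwise under tensor products.

\begin{prop}\label{schur}
Suppose that $k$ has size $(\omega_0,\omega_1)$, and that the ideals involved satisfy \eqref{range}. If $|\Psi'|$ is right invariant under $R^\times$, then
\begin{equation}\label{row}
\iint_{[H]^2}|\Psi'(x)|^2\sum_{\gamma\in G(F)}|\tilde k(x^{-1}\gamma y)|\,dx\,dy\ll Q^{n+\eps}\big(\omega_0+Q^{-n}\omega_1\big)\|\Psi'\|^2.
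\end{equation}
If $k^\vee$ also satisfies the hypotheses on $k$, then $I(k)\ll Q^{n+\eps}(\omega_0+Q^{-n}\omega_1)$.
\end{prop}

\begin{proof}
Unfolding the integral over $y$ gives
\[
\int_{[H]}\sum_{\gamma\in G(F)}|\tilde k(x^{-1}\gamma y)|\,dy=\sum_{z\in G(F)e}\tilde k^\sharp(x^{-1}z).
\]
The function $\tilde k^\sharp$ is a product of local factors, which we bound in turn.
\begin{itemize}
\item At infinity the factor is $O(1)$.
\item At finite $v\in S$ it is $O(1)$ and is supported on $K_ve\subset L_v$. This forces $\langle z,e\rangle=\langle x_v^{-1}z,e\rangle\ne0$.
\item At $v\notin S'\cup\cV$ it is at most $\one_{L_v}$.
\item At $w$ it is $\ll Q^n\one_\cX$, by \eqref{J} and \eqref{volJ}.
\end{itemize}
Now replace $x$ by $xs^{-1}$ and average over $s\in R^\times$. This does not change $|\Psi'(x)|$. So the left side of \eqref{row} is
\[
\ll Q^n\int_{[H]}|\Psi'(x)|^2\sum_\fa c_\fa\sum_{z\in Z(x,\fa)}\nu(x_w^{-1}z)\,dx,
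\]
and Proposition \ref{count} gives \eqref{row}. For the last assertion, use $2|\Psi(x)\Psi(y)|\le|\Psi(x)|^2+|\Psi(y)|^2$, and apply \eqref{row} to $k$ and to $k^\vee$.
\end{proof}

\section{Centred Hecke operators}\label{sec:hecke}

Fix a split place $v\notin S'$. In this section $p=q_v$, and $\varpi$ is a uniformizer of $F_v$. We identify right $K_v$-invariant functions on $G_v$ with functions of the lattice $g\Lambda_0$. Thus $\one_\Lambda$ is the characteristic function of $\{g:g\Lambda_0=\Lambda\}$.

\subsection{Lattices transverse to $e$}
Let $\cA_j$ be the set of sublattices $\Lambda\subset\Lambda_0$ of index $p^j$ such that $\Lambda+\cO_ve_+=\Lambda_0$. These are the kernels of the linear forms $\zeta:\Lambda_0\to\cO_v/\varpi^j$ with $\zeta(e_+)=1$. So $|\cA_j|=p^{jn}$. Put
\[
U_j=p^{-jn/2}\one_{\cA_j},\qquad \Omega=U_1*U_1^\vee-U_0.
\]
Note that $U_0=\one_{K_v}$. Let $\one_{j,k}$ be the characteristic function of $\varpi^{-j}\Lambda_0\oplus\varpi^{-k}\Lambda_0^*$. This lattice is $\fa^{-1}L_v$ for an ideal $\fa$ of norm $p^{j+k}$.

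\begin{lemma}\label{sizes}
The following bounds hold, where $j\in\{0,1,2\}$.
\[
\begin{array}{l|l|l}
\text{function }f&\text{upper bound for }f^\sharp&\text{size}\\ \hline
U_j*U_j^\vee&\sum_{k=0}^jp^{-kn}\one_{j,k}&(1,\ p^{jn})\\[2pt]
U_1^\vee&p^{-n/2}\one_{1,0}&(p^{-n/2},\ p^{n/2})\\[2pt]
U_1&p^{n/2-1}\one_{0,0}+p^{-n/2}\one_{0,1}&(p^{n/2-1},\ p^{n/2})\\[2pt]
\Omega&p^{-1}\one_{1,0}+p^{-n}\one_{1,1}&(p^{-1},\ p^n)
\end{array}
\]
\end{lemma}

\begin{proof}
The function $\one_\Lambda*\one_{\cA_j}^\vee$ is the characteristic function of $\{g:g^{-1}\Lambda\in\cA_j\}$. If $g$ lies in this set and $z=ge$, then
\begin{equation}\label{determined}
g\Lambda_0=\Lambda+\cO_vz_+,\qquad[g\Lambda_0:\Lambda]=p^j,\qquad z_-\in(g\Lambda_0)^*\subset\Lambda^*.
\end{equation}
So $z$ and $\Lambda$ determine $g$ up to right multiplication by $K_{H,v}$. Hence
\begin{equation}\label{basic}
(\one_\Lambda*\one_{\cA_j}^\vee)^\sharp(z)\le
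\begin{cases}1&\text{if }\varpi^jz_+\in\Lambda\text{ and }z_-\in\Lambda^*,\\0&\text{otherwise.}\end{cases}
\end{equation}
We combine this with two counts.

(a) Let $k\ge0$ be minimal with $\varpi^kz_-\in\Lambda_0^*$. Then at most $p^{(j-k)n}$ lattices $\Lambda\in\cA_j$ satisfy $z_-\in\Lambda^*$, and none do if $k>j$. Indeed, if $\Lambda=\ker\zeta$, then $\Lambda^*/\Lambda_0^*$ is cyclic and generated by $\varpi^{-j}\zeta$. So $\varpi^kz_-$ is a unit multiple of $\zeta$ modulo $\varpi^k$. Together with $\zeta(e_+)=1$, this determines $\zeta$ modulo $\varpi^k$.

(b) A primitive vector of $\Lambda_0$ lies in at most $p^{n-1}$ members of $\cA_1$. Indeed, the condition that $\zeta$ kills it is either inconsistent with $\zeta(e_+)=1$ or linearly independent of it.

The first row of the table follows from \eqref{basic} and (a). The second follows from \eqref{basic}, since $U_1^\vee=U_0*U_1^\vee$.

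For the third row, write $U_1=U_1*U_0^\vee$. We must count $\Lambda\in\cA_1$ with $z_+\in\Lambda$ and $z_-\in\Lambda^*$. If $z_-\notin\Lambda_0^*$, there is at most one, by (a). If $z_-\in\Lambda_0^*$, then $z_+$ is primitive because $z_-(z_+)=1$, and (b) applies.

For the last row, let $g$ be in the support of $\Omega$, and put $z=ge$. Suppose first that $z_+\in\Lambda_0$. Then $g\in K_v$, by \eqref{determined}. So $z\in L_v$, and (b) gives
\[
|\Omega(g)|=p^{-n}\#\{\Lambda\in\cA_1:z_+\in\Lambda\}\le p^{-1}.
\]
Hence $\Omega^\sharp(z)\le p^{-1}$. Now suppose that $z_+\notin\Lambda_0$. Then $U_0$ does not contribute. Every $\Lambda\in\cA_1$ counted by \eqref{basic} contains the primitive vector $\varpi z_+$. There are at most $p^{n-1}$ such $\Lambda$ by (b), and at most one if $z_-\notin\Lambda_0^*$ by (a).
\end{proof}

\subsection{Centring}
Let $T$ be $p^{-n/2}$ times the characteristic function of the set of all sublattices of index $p$ in $\Lambda_0$. It lies in the spherical Hecke algebra, and $\pi(T)\phi=\lambda_\pi(v)\phi$.

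Let $\mathcal H$ be a set of representatives for the cosets $hK_{H,v}\subset H_v$ such that $h\Lambda_0$ contains $\Lambda_0$ with index $p$. Define $\mu=\mu_v$ by
\begin{equation}\label{mu}
\sum_{h\in\mathcal H}\sigma(h)\Psi=p^{n/2}\mu\,\Psi.
\end{equation}
The Hecke eigenvalue here has absolute value $p^{(n-1)/2}|\lambda_\sigma(v)|$. So $|\mu|=p^{-1/2}|\lambda_\sigma(v)|\ll1$. Define the spherical functions
\[
B=T-\mu U_0,\qquad C=B*B^\vee-U_0,
\]
and put $\beta_v=\lambda_\pi(v)-\overline{\mu_v}$. By \eqref{spec},
\begin{equation}\label{eigen}
\langle\phi,\Theta[B]\rangle=\beta_v\cP,\qquad\langle\phi,\Theta[C]\rangle=(|\beta_v|^2-1)\cP.
\end{equation}

Call a lattice \emph{adapted} if it lies in $H_v\Lambda_0$. Equivalently, it is the direct sum of $\cO_ve_+$ and a lattice in $\ker e_-$. A sublattice of an adapted lattice is adapted if and only if it contains $e_+$. For fixed $x_0\in H(\A)$, we view $x\mapsto\Psi(x_0x)$ on $H_v$ as a function of the adapted lattice $x\Lambda_0$, still denoted by $\Psi$.

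\begin{lemma}
For every spherical function $f$ on $G_v$ we have
\begin{equation}\label{centre}
\Theta[B*f]=\Theta[U_1*f].
\end{equation}
This remains true after tensoring both functions with any test function at a second place.
\end{lemma}

\begin{proof}
The function $T-U_1$ is $p^{-n/2}$ times the characteristic function of the set of sublattices of index $p$ which contain $e_+$. For a lattice $\Lambda'$, consider
\[
\int_{H_v}\Psi(x_0x)\,(T-U_1)(x^{-1}\Lambda')\,dx.
\]
This vanishes unless $\Lambda'$ is adapted. In that case it is $p^{-n/2}$ times the sum of $\Psi$ over the adapted lattices which contain $\Lambda'$ with index $p$. By \eqref{mu}, this equals $\mu\Psi(\Lambda')$. Therefore
\[
\int_{H_v}\Psi(x_0x)\,(B-U_1)(x^{-1}g)\,dx=0\qquad\text{for all }x_0\in H(\A),\ g\in G_v.
\]
This identity is preserved by right convolution with $f$. Inserting it in the definition of $\Theta$ proves the lemma.
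\end{proof}

\subsection{The norm of $\Theta[C]$}

\begin{lemma}\label{fourth}
If $4^{[F:\mathbb Q]}p^4<Q^2$, then $\|\Theta[C]\|^2\ll Q^{n+\eps}$.
\end{lemma}

\begin{proof}
We have $p^2<Q$. So Lemma \ref{sizes} and Proposition \ref{schur} give
\begin{equation}\label{Uj}
\|\Theta[U_j]\|^2\ll Q^{n+\eps}\qquad(j=0,1,2).
\end{equation}
The spherical Hecke algebra is commutative, so \eqref{geom} gives $\|\Theta[B*B^\vee]\|=\|\Theta[B*B]\|$. By \eqref{centre},
\[
\Theta[B*B]=\Theta[U_1*T]-\mu\Theta[U_1].
\]

The number $p^n(U_1*T)(\Lambda')$ counts the $\Lambda\in\cA_1$ which contain $\Lambda'$ with index $p$. If $\Lambda_0/\Lambda'$ is cyclic of order $p^2$, this number is $1$ when $\Lambda'\in\cA_2$, and $0$ otherwise. If $\Lambda_0/\Lambda'\cong(\cO_v/\varpi)^2$, it is $p$ when $e_+\notin\Lambda'$, and $0$ otherwise. Thus
\[
U_1*T=U_2+p^{1-n}\one_{\mathcal B},\qquad\mathcal B=\{\Lambda'\subset\Lambda_0:\Lambda_0/\Lambda'\cong(\cO_v/\varpi)^2,\ e_+\notin\Lambda'\}.
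\]
In view of \eqref{Uj}, it remains to prove that
\begin{equation}\label{goal}
\|\Theta[\one_{\mathcal B}]\|^2\ll p^{2n-2}Q^{n+\eps}.
\end{equation}

For $\Lambda\in\cA_1$ define the partial Hecke sum
\[
\Psi_\Lambda=\sum_{h\in\mathcal H:\ \varpi h\Lambda_0\subset\Lambda}\sigma(h)\Psi.
\]
It transforms under $R^\times$ by the same character as $\Psi$. We claim that
\begin{equation}\label{partial}
\Theta[\one_{\mathcal B}]=\sum_{\Lambda\in\cA_1}\Theta_{\Psi_\Lambda}[\one_\Lambda].
\end{equation}
To prove this, fix $x_0\in H(\A)$ and a lattice $\Lambda'$, and compare
\[
\int_{H_v}\Psi(x_0x)\one_{\mathcal B}(x^{-1}\Lambda')\,dx
\qquad\text{and}\qquad
\sum_{\Lambda\in\cA_1}\int_{H_v}\Psi_\Lambda(x_0x)\one_\Lambda(x^{-1}\Lambda')\,dx.
\]
Both vanish unless $\Lambda''=\Lambda'+\cO_ve_+$ is adapted and contains $\Lambda'$ with index $p$. In that case the second integral is over the single coset $\{x:x\Lambda_0=\Lambda''\}$. Both expressions then equal the sum of $\Psi(\Lambda''')$ over the adapted lattices $\Lambda'''$ which contain $\Lambda''$ with index $p$ and satisfy $\varpi\Lambda'''\subset\Lambda'$. This proves \eqref{partial}.

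Expand the squared norm of \eqref{partial} by \eqref{geom}, and use
\[
2|\Psi_{\Lambda_1}(x)\Psi_{\Lambda_2}(y)|\le|\Psi_{\Lambda_1}(x)|^2+|\Psi_{\Lambda_2}(y)|^2.
\]
The kernels $\one_{\Lambda_1}*\one_{\Lambda_2}^\vee$ are nonnegative, and the two resulting terms are equal by symmetry. We obtain
\[
\|\Theta[\one_{\mathcal B}]\|^2\le\sum_{\Lambda\in\cA_1}\iint_{[H]^2}|\Psi_\Lambda(x)|^2\sum_{\gamma\in G(F)}|\tilde k_\Lambda(x^{-1}\gamma y)|\,dx\,dy,
\qquad k_\Lambda=\one_\Lambda*\one_{\cA_1}^\vee.
\]
By \eqref{basic} we have $k_\Lambda^\sharp\le\one_{1,1}$, so $k_\Lambda$ has size $(1,p^{2n})$. Hence \eqref{row} gives
\[
\|\Theta[\one_{\mathcal B}]\|^2\ll Q^{n+\eps}\sum_{\Lambda\in\cA_1}\|\Psi_\Lambda\|^2.
\]

Consider the kernel of $e_-$ on $\Lambda_0/\varpi\Lambda_0$, a space of dimension $n$. The elements $h\in\mathcal H$ correspond to its lines, via $h\mapsto\varpi h\Lambda_0/\varpi\Lambda_0$. The lattices $\Lambda\in\cA_1$ correspond to the linear forms on it. The condition $\varpi h\Lambda_0\subset\Lambda$ says that the form kills the line. One line is killed by $p^{n-1}$ forms, and two distinct lines by $p^{n-2}$ forms. Since $|\mathcal H|\le2p^{n-1}$, formula \eqref{mu} gives
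\[
\sum_{\Lambda\in\cA_1}\|\Psi_\Lambda\|^2=p^{n-2}\Big\|\sum_{h\in\mathcal H}\sigma(h)\Psi\Big\|^2+(p^{n-1}-p^{n-2})|\mathcal H|\le(|\mu|^2+2)p^{2n-2}.
\]
This proves \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{period}}\label{sec:amp}

We now attach a subscript $v$ to the functions of \S\ref{sec:hecke}. Let $(u_v)_{v\in\cV_N}$ be complex numbers with $|u_v|\le1$.

\subsection*{The linear amplifier}
Let $N\le Q^{n/(n+1)}$. All ideals in this step have norm at most $4N^2$, so \eqref{range} holds for large $Q$. By \eqref{centre} we have $\Theta[B_v]=\Theta[U_{1,v}]$. Lemma \ref{sizes} and Proposition \ref{schur} give
\[
\|\Theta[B_v]\|^2\ll Q^{n+\eps}(1+N^nQ^{-n})\ll Q^{n+\eps}.
\]
Let $v\ne v'$ be in $\cV_N$. By Lemma \ref{sizes}, the function $U_{1,v}\otimes U_{1,v'}^\vee$ and its adjoint both have size $(N^{-1},N^n)$. Hence
\[
\langle\Theta[B_v],\Theta[B_{v'}]\rangle=I(U_{1,v}\otimes U_{1,v'}^\vee)\ll Q^{n+\eps}(N^{-1}+N^nQ^{-n})\ll Q^{n+\eps}N^{-1}.
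\]
Therefore $\|\sum_vu_v\Theta[B_v]\|^2\ll Q^{n+\eps}N$. Pair this function with $\phi$, and choose the phases $u_v$ suitably. By \eqref{eigen} and Cauchy--Schwarz,
\begin{equation}\label{amp1}
|\cP|\sum_{v\in\cV_N}|\beta_v|\ll Q^{n/2+\eps}N^{1/2}\qquad\text{for }N\le Q^{n/(n+1)}.
\end{equation}

\subsection*{The quadratic amplifier}
Let $N\le Q^{n/(2n+1)}$. All ideals in this step have norm at most $16N^4=o(Q^2)$, so \eqref{range} holds for large $Q$. Lemma \ref{fourth} gives $\|\Theta[C_v]\|^2\ll Q^{n+\eps}$.

For $v\ne v'$ in $\cV_N$, formula \eqref{geom} gives
\begin{align*}
\langle\Theta[C_v],\Theta[C_{v'}]\rangle&=I(C_v\otimes C_{v'})\\
&=\|\Theta[B_v\otimes B_{v'}]\|^2-\|\Theta[B_v]\|^2-\|\Theta[B_{v'}]\|^2+\|\Theta[U_0]\|^2.
\end{align*}
By \eqref{centre}, we may replace each $B$ by $U_1$ in the last line. Reassembling the four terms gives
\[
\langle\Theta[C_v],\Theta[C_{v'}]\rangle=I(\Omega_v\otimes\Omega_{v'}).
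\]
The function $\Omega_v\otimes\Omega_{v'}$ is self-adjoint, and has size $(N^{-2},N^{2n})$ by Lemma \ref{sizes}. So Proposition \ref{schur} gives
\[
\langle\Theta[C_v],\Theta[C_{v'}]\rangle\ll Q^{n+\eps}(N^{-2}+N^{2n}Q^{-n})\ll Q^{n+\eps}N^{-1}.
\]
Therefore $\|\sum_vu_v\Theta[C_v]\|^2\ll Q^{n+\eps}N$. As before, we obtain
\begin{equation}\label{amp2}
|\cP|\sum_{v\in\cV_N}\big||\beta_v|^2-1\big|\ll Q^{n/2+\eps}N^{1/2}\qquad\text{for }N\le Q^{n/(2n+1)}.
\end{equation}

\subsection*{Conclusion}
Every complex number $\beta$ satisfies $|\beta|+\big||\beta|^2-1\big|\ge1$. Add \eqref{amp1} and \eqref{amp2} with $N=Q^{n/(2n+1)}$, and use $|\cV_N|\gg N/\log N$. This gives
\[
|\cP|^2\ll Q^{n+\eps}N^{-1}=Q^{\,n-\frac n{2n+1}+\eps}.
\]
If $\sigma$ is tempered, then $\mu_v\ll N^{-1/2}$ for $v\in\cV_N$. So \eqref{RS} implies $\sum_{v\in\cV_N}|\beta_v|\gg N/\log N$ for $N=Q^{n/(n+1)}$. Then \eqref{amp1} alone gives $|\cP|^2\ll Q^{\,n-\frac n{n+1}+\eps}$. This completes the proof of Theorem \ref{period}. \qed

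\end{document}
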